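\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Problem}[Theorem]{Problem}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Plurisubharmonic functions along Brownian paths]
{Integrability and pluripolarity along Brownian paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost every Brownian path in $\mathbb{C}^{n}$ has the following property:
for all plurisubharmonic functions $u$ at once, $e^{-2u}$ is locally integrable along the path
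exactly at the points where the Lelong number of $u$ is less than one.
The path also meets every pluripolar set in a set of times of Hausdorff dimension zero.
For a fixed compact set of times, we show that the image is pluripolar if and only if
a critical Bessel capacity of the set vanishes.
This includes a sharpening, for compact sets, of Labutin's metric condition for pluripolarity.
\end{abstract}

\maketitle

\section{Introduction}

Let $u\not\equiv-\infty$ be plurisubharmonic on a domain in $\CC^{n}$, and put
$$u_{r}(x):=\max_{|z-x|\leq r}u(z).$$
This is a convex increasing function of $\log r$.
Its limiting slope as $r\to0$ is the Lelong number $\nu(u,x)$.
A set is pluripolar if it is locally contained in a set of the form $\{u=-\infty\}$.

The Lelong number controls integrability with respect to the Lebesgue measure:

\begin{Theorem}\label{t:skoda}\cite{Sk}
If $\nu(u,x)<1$, then $e^{-2u}$ is integrable near $x$.
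\end{Theorem}

The converse holds only for $n=1$.
Integrability of $e^{-cu}$ for small $c>0$ is also known for some singular measures,
such as Monge-Amp\`ere measures of H\"older continuous potentials \cite{DNS}
and volume measures of generic real submanifolds \cite{Vu}, which have real dimension at least $n$.
Such measures vanish on pluripolar sets, so one is led to ask how thin a non-pluripolar set can be.

For $n\geq2$ real analytic curves are pluripolar,
and so are the graphs of quasianalytic functions on the circle \cite{CLP}.
Diederich and Forn{\ae}ss showed that smoothness is not enough:

\begin{Theorem}\cite{DF}
There is a smooth real curve in $\CC^{2}$ which is not pluripolar.
\end{Theorem}

Let $\Lambda_{a}$ be the Hausdorff measure with gauge $(\log\frac{1}{r})^{-a}$.
In the other direction, Labutin found a purely metric condition:

\begin{Theorem}\label{t:labutin}\cite{Lab}
If $K\subset\CC^{n}$ and $\Lambda_{n}(K)<\infty$, then $K$ is pluripolar.
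\end{Theorem}

Now let $X_{t}$ be the standard Brownian motion in $\CC^{n}=\RR^{2n}$.
For $n=1$ its potential theory is classical.
The image of a compact set $E\subset[0,1]$ is almost surely polar if $E$ has logarithmic capacity zero,
and almost surely non-polar otherwise (see \cite{Kah}).
By Kaufman's uniform dimension theorem \cite{Kau},
almost every path meets every polar set in a set of times of dimension zero.

For $n\geq2$ these results give no information.
A pluripolar set may have dimension $2n-2\geq2$,
and the whole path has Newtonian capacity zero (see \cite{MP}).
This raises the following problem.
We do not know a printed source for it in this form,
and we know of no earlier answer to either part.

\begin{Problem}\label{p:main}
Let $n\geq2$.

$(1)$ How singular can a plurisubharmonic function be along a Brownian path,
if the function is allowed to depend on the path?

$(2)$ For which compact sets $E\subset[0,1]$ is $X(E)$ pluripolar?
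\end{Problem}

Our answer to the first part is that the one-variable criterion holds along the path,
with the constant of Theorem \ref{t:skoda}.

\begin{Theorem}\label{t:main}(main theorem)
Let $n\geq2$. Almost every Brownian path in $\CC^{n}$ has the following properties.

$(1)$ For every $s\in[0,1]$ and every plurisubharmonic function $u$ near $X_{s}$,
the function $t\mapsto e^{-2u(X_{t})}$ is integrable near $s$ if and only if $\nu(u,X_{s})<1$.

$(2)$ Let $0<\beta\leq1$, and let $\mu$ be any measure on $[0,1]$ with $\mu(I)\leq C|I|^{\beta}$
for all intervals $I$. For $s,u$ as above with $\nu(u,X_{s})<\beta$,
the function $e^{-2u(X_{t})}$ is $\mu$-integrable near $s$.

$(3)$ For every pluripolar set $A\subset\CC^{n}$ we have
$\Lambda_{2n+7}(\{t\in[0,1]:X_{t}\in A\})=0$.
\end{Theorem}

The content lies in the order of the quantifiers.
A pluripolar set given in advance is almost surely never hit at positive times,
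whereas here $u$, $\mu$ and $A$ are chosen after the path.

For the second part, define the energy of a probability measure $\mu$ on $\RR^{q}$ by
$$\mathcal{E}_{n}(\mu):=\int\!\!\int_{0}^{1}\mu(\BB(t,r))^{1/n}\,\frac{dr}{r}\,d\mu(t),$$
where $\BB(t,r)$ is the open ball.
By Wolff's inequality (\cite{HW}, see also \cite{AH}),
a compact set in $\RR^{q}$ carries a probability measure of finite energy
if and only if its Bessel capacity $C_{q/(n+1),\,n+1}$ is positive.

\begin{Theorem}\label{t:capacity}
For a compact set $E\subset[0,1]$ the following are equivalent:

$(1)$ $E$ carries a probability measure $\mu$ with $\mathcal{E}_{n}(\mu)<\infty$;

$(2)$ $X(E)\subset\CC^{n}$ is almost surely non-pluripolar;

$(3)$ $F(E)$ is non-pluripolar for some H\"older continuous map $F:E\to\CC^{n}$.
\end{Theorem}

Brownian paths are H\"older continuous, so $X(E)$ is almost surely pluripolar when $(1)$ fails.
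The implication $(3)\Rightarrow(1)$ is proved for compact subsets of any $\RR^{q}$,
and the identity map gives

\begin{Corollary}\label{c:metric}
A compact set $K\subset\CC^{n}$ with $C_{2n/(n+1),\,n+1}(K)=0$ is pluripolar.
\end{Corollary}

For compact sets this is strictly stronger than Theorem \ref{t:labutin}
(see Remark \ref{r:cantor}).

Section 2 contains an analytic and a probabilistic estimate,
both concerning tubes around algebraic hypersurfaces.
Section 3 combines them to prove Theorem \ref{t:main}.
Section 4 proves Theorem \ref{t:capacity} by estimating Vandermonde determinants
from above and from below.

\section{Preparatory results}

Throughout, $n\geq2$, the zero set of a polynomial $P$ is denoted by $Z(P)$,
and $C$ is a positive constant which may change from line to line.

\subsection{Transfinite diameter}

Let $N_{d}=\binom{n+d}{n}$, and for $z_{1},\dots,z_{N_{d}}\in\CC^{n}$ let
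$$V_{d}(z_{1},\dots,z_{N_{d}}):=\det(z_{j}^{\gamma})_{|\gamma|\leq d,\;1\leq j\leq N_{d}}.$$
This is a homogeneous polynomial of degree $l_{d}=\frac{n}{n+1}dN_{d}$.
The number $l_{d}$ is comparable to $d^{n+1}$ and to $N_{d}^{1+1/n}$,
and $\log N_{d}!=o(l_{d})$.
For a compact set $K$ put $\delta_{d}(K):=\max_{K^{N_{d}}}|V_{d}|^{1/l_{d}}$.

\begin{Theorem}\label{t:LT}(\cite{Za}, \cite{LT})
The limit $\delta(K)=\lim_{d\to\infty}\delta_{d}(K)$ exists,
and $K$ is pluripolar if and only if $\delta(K)=0$.
\end{Theorem}

\subsection{$L^{2}$ extension from a point}

\begin{Theorem}\label{t:OT}\cite{OT}
There is a constant $C_{0}=C_{0}(n)$ with the following property.
If $\varphi$ is plurisubharmonic on $\BB(0,4)\subset\CC^{n}$ and $\varphi(y)>-\infty$,
then some holomorphic function $f$ on $\BB(0,4)$ satisfies
$$f(y)=e^{\varphi(y)},\qquad\int_{\BB(0,4)}|f|^{2}e^{-2\varphi}\leq C_{0}^{2}.$$
\end{Theorem}

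\subsection{Zeros on a complex line}

\begin{Lemma}\label{l:line}
If $\deg P\leq D$ and $|P(y)|>e|P(x)|$, then $\dist(x,Z(P))\leq D|y-x|$.
\end{Lemma}

\begin{proof}
We may assume $P(x)\neq0$.
Then $P(x+\zeta(y-x))=P(x)\prod_{i}(1-\zeta/\zeta_{i})$, with at most $D$ factors.
If all $|\zeta_{i}|>D$, then $|P(y)|\leq(1+1/D)^{D}|P(x)|\leq e|P(x)|$, a contradiction.
\end{proof}

\subsection{Points where a plurisubharmonic function drops}

The next proposition is a finite-scale form of Demailly's proof of Siu's analyticity theorem \cite{De}.
The device of extending from a moving point, and comparing on a complex line
with a nearby point where the extension must be small, is also used in \cite[Section 5]{GZ}.

\begin{Proposition}\label{p:tube}
There are constants $C,L_{*}$, depending only on $n$, with the following property.
Let $u<0$ be plurisubharmonic on $\BB(0,4)$.
Let $L\geq L_{*}$, $r=e^{-L}$, $T\geq1$ and $0<\varepsilon\leq1$. Then the set
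$$G:=\{x\in\BB(0,1):\ u_{r}(x)\geq-T,\ \ u_{r^{2}}(x)\leq u_{r}(x)-\varepsilon\}$$
lies within distance $(D+1)r$ of $Z(P)$,
for some integer $1\leq D\leq CTL/\varepsilon$ and some polynomial $P\not\equiv0$ of degree at most $D$.
\end{Proposition}

\begin{proof}
We may assume $G\neq\emptyset$.
Let $x_{1},\dots,x_{p}$ be a maximal $r$-separated subset of $G$.
Then $p\leq(3/r)^{2n}\leq r^{-3n}$.
Choose $y_{i}$ with $|y_{i}-x_{i}|\leq r$ and $u(y_{i})=u_{r}(x_{i})$, and put
$$m:=9nL/\varepsilon,\qquad M_{i}:=e^{mu(y_{i})}\geq e^{-mT}.$$
Theorem \ref{t:OT} gives $f_{i}$ with $f_{i}(y_{i})=M_{i}$ and $\int|f_{i}|^{2}e^{-2mu}\leq C_{0}^{2}$.

Let $f=\sum_{i}\zeta_{i}f_{i}$, where the $\zeta_{i}$ are independent and uniformly distributed
on the disc $\{|\zeta|\leq p\}$.
Given the other coefficients, the inequality $|f(y_{i})|<M_{i}/2$
confines $\zeta_{i}$ to a disc of radius $1/2$, so it has probability at most $1/(4p^{2})$.
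Hence the coefficients can be fixed so that
\begin{equation}\label{e:f}
|f(y_{i})|\geq M_{i}/2\ \text{ for all }i,\qquad
\Big(\int|f|^{2}e^{-2mu}\Big)^{1/2}\leq C_{0}p^{2}\leq C_{0}r^{-6n}.
\end{equation}
The mean value inequality on $\BB(x_{i},r^{2})$ gives, for $L_{*}$ large,
$$|f(x_{i})|\leq Cr^{-8n}e^{mu_{r^{2}}(x_{i})}
\leq Cr^{-8n}e^{-m\varepsilon}M_{i}=Cr^{n}M_{i}\leq M_{i}/20.$$

Since $u<0$, \eqref{e:f} also gives $|f|\leq Cr^{-6n}$ on $\BB(0,3)$.
So the Taylor polynomial $P$ of $f$ of degree $D$ satisfies
$|f-P|\leq Cr^{-6n}(2/3)^{D}$ on $\BB(0,2)$.
This is at most $e^{-mT}/20$ for some $D\leq CTL/\varepsilon$.
Then $|P(y_{i})|\geq\frac{9}{20}M_{i}$ and $|P(x_{i})|\leq\frac{2}{20}M_{i}$.
By Lemma \ref{l:line}, $\dist(x_{i},Z(P))\leq Dr$.
Every point of $G$ is within $r$ of some $x_{i}$, which proves the proposition.
\end{proof}

\subsection{Visits of a Brownian path to a hypersurface}

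As in Kaufman's theorem, we combine an exponential tail estimate with a union bound.
The facts about Brownian motion that we use can be found in \cite{MP}.

\begin{Proposition}\label{p:visits}
For almost every path there is a constant $C$ with the following property.
For all integers $k\geq1$ and $1\leq D\leq2^{k}$,
and all polynomials $P\not\equiv0$ of degree at most $D$, the set
$$\{t\in[0,1]:\ \dist(X_{t},Z(P))\leq2^{-k}\}$$
can be covered by at most $CD^{n+2}k^{2}$ intervals of length $4^{-k}$.
\end{Proposition}

\begin{proof}
It suffices to fix an integer $R\geq1$ and to cover those times for which also $|X_{t}|\leq R$.
Until the last sentence, the constants depend only on $n$ and $R$. Put $\rho=2^{-k}$.

\emph{Step 1: one polynomial.}
Let $Q\not\equiv0$ have degree at most $D$, and put
$$Y=Y(Q):=\{z:\ |z|\leq R,\ \dist(z,Z(Q))\leq2\rho\}.$$
Let $Y'$ be the $\rho$-neighborhood of $Y$.
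The $(2n-2)$-dimensional volume of $Z(Q)\cap\BB(x,s)$ is at most $CDs^{2n-2}$,
and it is at least $s^{2n-2}/C$ if $x\in Z(Q)$ (see \cite{Ch}).
So for $s\geq\rho$ a $\rho$-separated subset of $Z(Q)\cap\BB(x,s+3\rho)$
has at most $CD(s/\rho)^{2n-2}$ points, and therefore
$$\mathrm{vol}(Y'\cap\BB(x,s))\leq CD\rho^{2}s^{2n-2}.$$
The Green function of $\RR^{2n}$ is a multiple of $|x-y|^{2-2n}$.
Splitting $Y'$ into its parts in $\BB(x,\rho)$ and in at most $Ck$ dyadic shells around $x$, we get
\begin{equation}\label{e:green}
\Ex_{x}\int_{0}^{\infty}1_{Y'}(X_{t})\,dt\leq CDk\rho^{2}\qquad(|x|\leq R).
\end{equation}

Define stopping times
$$\tau_{1}=\inf\{t\geq0:X_{t}\in Y\},\qquad\tau_{i+1}=\inf\{t\geq\tau_{i}+\rho^{2}:X_{t}\in Y\},$$
and let $\mathcal{N}(Q)$ be the number of finite $\tau_{i}$.
The intervals $[\tau_{i},\tau_{i}+\rho^{2}]$ have disjoint interiors and cover $\{t:X_{t}\in Y\}$.
Given $\tau_{i}<\infty$, the path stays in $Y'$ during the $i$-th interval
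with probability at least $1/C$, by scaling.
So \eqref{e:green} gives $\Ex_{x}\mathcal{N}(Q)\leq CDk$.
Hence there is an integer $b\leq CDk$, independent of $Q$,
with $\Pb_{x}(\mathcal{N}(Q)>b)\leq e^{-1}$ for all $|x|\leq R$.
The strong Markov property at the times $\tau_{b+1},\tau_{2b+1},\dots$ yields
\begin{equation}\label{e:tail}
\Pb(\mathcal{N}(Q)>jb)\leq e^{-j}\qquad(j=1,2,\dots).
\end{equation}

\emph{Step 2: a finite family of polynomials.}
Use the supremum norm on $\overline{\BB}(0,R+2)$, and put
$$\eta:=\frac{1}{5}\Big(\frac{\rho}{(2R+3)D}\Big)^{D}.$$
The unit sphere of the space of polynomials of degree at most $D$
contains an $\eta$-dense subset $\mathcal{Q}$ with at most $(3/\eta)^{2N_{D}}$ elements.
As $D\leq2^{k}$, we have $\log\#\mathcal{Q}\leq CD^{n+1}k$.

Let $\|P\|=1$, and choose $Q\in\mathcal{Q}$ with $\|P-Q\|\leq\eta$.
Let $z\in Z(P)$ with $|z|\leq R+1$.
Since $\overline{\BB}(0,R+2)\subset\overline{\BB}(z,2R+3)$,
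Bernstein's growth inequality on the complex lines through $z$
gives a point $y$ with $|y-z|\leq\rho/D$ and $|P(y)|\geq5\eta$.
Then $|Q(y)|\geq4\eta$ and $|Q(z)|\leq\eta$,
so $\dist(z,Z(Q))\leq\rho$ by Lemma \ref{l:line}. Thus
\begin{equation}\label{e:net}
\{x:\ |x|\leq R,\ \dist(x,Z(P))\leq\rho\}\subset Y(Q).
\end{equation}

\emph{Step 3: the union bound.}
Apply \eqref{e:tail} with $j=\lceil\log\#\mathcal{Q}\rceil+D+k$.
Outside an event of probability at most $e^{-D-k}$,
we have $\mathcal{N}(Q)\leq CD^{n+2}k^{2}$ for all $Q\in\mathcal{Q}$.
By \eqref{e:net} and the Borel-Cantelli lemma,
almost surely the assertion holds for all but finitely many pairs $(D,k)$.
The remaining pairs are absorbed by a constant depending on the path.
\end{proof}

\section{Proof of Theorem \ref{t:main}}

Fix a continuous path which satisfies Proposition \ref{p:visits} and L\'evy's estimate
\begin{equation}\label{e:levy}
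|X_{t}-X_{s}|^{2}\leq C|t-s|\log\frac{1}{|t-s|}\qquad(s,t\in[0,1],\ 0<|t-s|\leq1/2).
\end{equation}
Almost every path does. The rest of this section is deterministic.

\subsection{Sublevel sets along the path}

\begin{Proposition}\label{p:cover}
Let $u$ be plurisubharmonic near $x_{0}$, and let $a>\nu(u,x_{0})$.
There are a neighborhood $U$ of $x_{0}$ and a constant $C$ such that, for all large $L$, the set
$$\{t\in[0,1]:\ X_{t}\in U,\ u(X_{t})<-aL\}$$
is covered by the union of families $\mathcal{J}_{0},\mathcal{J}_{1},\dots$ of intervals,
where $\mathcal{J}_{j}$ consists of at most $CL_{j}^{2n+6}$ intervals
of length at most $CL_{j}^{4}e^{-2L_{j}}$, and $L_{j}=2^{j}L$.
\end{Proposition}

\begin{proof}
Choose $0<\sigma\leq1$ and $c\in\RR$ so that $v(z):=u(x_{0}+\sigma z)-c$
is defined and negative on $\BB(0,4)$.
Fix $a'$ with $\nu(u,x_{0})<a'<a$,
and then $r_{*}<1$ with $v_{r_{*}}(0)-v_{r_{*}/e}(0)<a'$.
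For fixed $r$ the function $v_{r}$ is continuous,
because $v_{r-|z-z'|}(z)\leq v_{r}(z')\leq v_{r+|z-z'|}(z)$.
So there is a neighborhood $U'\subset\BB(0,1)$ of $0$ on which $v_{r_{*}}$ is bounded
and $v_{r_{*}}-v_{r_{*}/e}<a'$.
Convexity in $\log r$ gives
\begin{equation}\label{e:slope}
v_{r}\geq a'\log r-C\quad\text{on }U',\qquad0<r\leq r_{*}/e.
\end{equation}

Put $U=x_{0}+\sigma U'$, $T=aL+c$ and $r_{j}=e^{-L_{j}}$, so that $r_{j+1}=r_{j}^{2}$.
For large $L$, \eqref{e:slope} shows that $v_{r_{0}}\geq-T+1$ on $U'$.
Let $z\in U'$ satisfy $v(z)<-T$.
Since $v_{r}(z)$ decreases to $v(z)$ as $r\to0$, there is a least $j\geq0$ with
$$v_{r_{j+1}}(z)\leq v_{r_{j}}(z)-2^{-j-1},$$
and for this $j$ we have $v_{r_{j}}(z)\geq-T$.

Apply Proposition \ref{p:tube} to $v$, with $L_{j}$ in place of $L$ and with $\varepsilon=2^{-j-1}$.
Here $TL_{j}/\varepsilon\leq CL_{j}^{2}$.
In the original coordinates we obtain polynomials $P_{j}\not\equiv0$
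with $\deg P_{j}\leq C_{1}L_{j}^{2}$ and
$$U\cap\{u<-aL\}\subset\bigcup_{j\geq0}\big\{x:\ \dist(x,Z(P_{j}))\leq C_{1}L_{j}^{2}e^{-L_{j}}\big\},$$
where $C_{1}$ is independent of $j$ and $L$.
Let $k_{j}$ be the largest integer with $2^{-k_{j}}\geq C_{1}L_{j}^{2}e^{-L_{j}}$.
For large $L$ we have $1\leq k_{j}\leq2L_{j}$ and $C_{1}L_{j}^{2}\leq2^{k_{j}}$ for all $j$.
Proposition \ref{p:visits}, applied to $P_{j}$ and $k_{j}$, provides $\mathcal{J}_{j}$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

We begin with $(2)$.
Take $x_{0}=X_{s}$ and $\nu(u,x_{0})<a<\beta$.
Proposition \ref{p:cover} gives, for large $L$,
$$\mu(\{t:\ X_{t}\in U,\ u(X_{t})<-aL\})
\leq C\sum_{j\geq0}L_{j}^{2n+10}e^{-2\beta L_{j}}\leq CL^{2n+10}e^{-2\beta L}.$$
Summing over the integers $L$, we obtain
$$\int_{\{t:X_{t}\in U\}}e^{-2u(X_{t})}\,d\mu(t)
\leq C+C\sum_{L\geq1}e^{2a(L+1)}L^{2n+10}e^{-2\beta L}<\infty.$$
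The domain of integration is a neighborhood of $s$ in $[0,1]$, so $(2)$ holds.

For the Lebesgue measure, $(2)$ is one implication of $(1)$.
Conversely, if $\nu(u,X_{s})\geq1$, then $u(z)\leq\log|z-X_{s}|+C$ near $X_{s}$.
By \eqref{e:levy},
$$e^{-2u(X_{t})}\geq\frac{1}{C|t-s|\log(1/|t-s|)}$$
for $t$ near $s$, and the right-hand side is not integrable. This proves $(1)$.

For $(3)$, let $x_{0}\in A$, and let $u=-\infty$ on $A$ near $x_{0}$.
Apply Proposition \ref{p:cover} with any $a>\nu(u,x_{0})$, shrinking $U$ if necessary.
For every large $L$ the families $\mathcal{J}_{j}$ cover $\{t:X_{t}\in A\cap U\}$, and
$$\sum_{j\geq0}\sum_{I\in\mathcal{J}_{j}}\Big(\log\frac{1}{|I|}\Big)^{-2n-7}
\leq C\sum_{j\geq0}\frac{1}{L_{j}}\leq\frac{C}{L}.$$
So this set has $\Lambda_{2n+7}$-measure zero.
Countably many such neighborhoods $U$ cover $A$, and $(3)$ follows. \qed

\subsection{Two reformulations}

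Applying $(1)$ to the multiples of $u$, we see that one path computes all Lelong numbers at its points:

\emph{Almost surely, for every $s\in[0,1]$ and every plurisubharmonic $u$ near $X_{s}$,}
$$\sup\{c>0:\ e^{-2cu(X_{t})}\text{ is integrable near }s\}=1/\nu(u,X_{s}).$$

Part $(3)$ can be stated in the manner of Kaufman's theorem:

\emph{Almost surely, $X(E)$ is non-pluripolar for every $E\subset[0,1]$ with $\Lambda_{2n+7}(E)>0$,
and in particular for every $E$ of positive Hausdorff dimension.}

\section{Proof of Theorem \ref{t:capacity}}

The implication $(2)\Rightarrow(3)$ follows from \eqref{e:levy}.
We prove $(3)\Rightarrow(1)$ in Subsection \ref{s:upper},
and $(1)\Rightarrow(2)$ in Subsections \ref{s:tree}--\ref{s:gauss}.

\subsection{An upper bound for Vandermonde determinants}\label{s:upper}

We apply the interpolation determinant estimate of Laurent \cite{Lau} and Bombieri-Pila \cite{BP}
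at all scales simultaneously.

\begin{Proposition}\label{p:upper}
Let $E\subset\RR^{q}$ be compact, and let $F:E\to\CC^{n}$ be H\"older continuous of exponent $\alpha>0$.
If $F(E)$ is not pluripolar, then $E$ carries a probability measure of finite energy.
\end{Proposition}

\begin{proof}
Let $d$ be large and $N=N_{d}$.
By Theorem \ref{t:LT} there are $t_{1},\dots,t_{N}\in E$ with
\begin{equation}\label{e:fekete}
|V_{d}(F(t_{1}),\dots,F(t_{N}))|\geq e^{-Cl_{d}}.
\end{equation}
Let $\mu_{d}=\frac{1}{N}\sum_{j}\delta_{t_{j}}$,
and let $\mathcal{D}_{k}$ be the family of half-open dyadic cubes of side $2^{-k}$.
Fix $m\geq1$. No constant below depends on $m$ or $d$.

Choose a point $t_{I}\in I\cap E$ in each dyadic cube $I$ which meets $E$.
For $1\leq k\leq m$ and $t\in E$, put $F_{k}(t)=F(t_{I})$, where $t\in I\in\mathcal{D}_{k}$.
Put also $F_{0}=0$ and $F_{m+1}=F$. Then $|F_{k+1}-F_{k}|\leq C2^{-\alpha k}$.
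For $\lambda\in\CC^{m}$ define
$$z_{j}(\lambda):=\sum_{k=0}^{m}\lambda_{1}\cdots\lambda_{k}\,\big(F_{k+1}(t_{j})-F_{k}(t_{j})\big),
\qquad\Phi(\lambda):=V_{d}(z_{1}(\lambda),\dots,z_{N}(\lambda)).$$
Thus $\Phi(1,\dots,1)$ is the determinant in \eqref{e:fekete}.

Fix $1\leq k\leq m$. For $t_{j}\in I\in\mathcal{D}_{k}$ we can write
$z_{j}=c_{I}+\lambda_{k}w_{j}$, where $c_{I}$ and $w_{j}$ are polynomial in $\lambda$,
and $c_{I}$ is the same for all $t_{j}\in I$.
Expand the $j$-th column of the determinant in its Taylor series at $c_{I}$, and use multilinearity.
If two columns belonging to the same cube receive the same multi-index,
they are proportional and the term vanishes.
Hence $\Phi$ is divisible by $\lambda_{k}^{\theta_{k}}$, where
$$\theta_{k}:=\sum_{I\in\mathcal{D}_{k}}\Theta(N\mu_{d}(I))$$
and $\Theta(M)$ is the least possible sum of the degrees of $M$ distinct multi-indices.
For an integer $s\geq0$, at most $s^{n}$ multi-indices have degree less than $s$.
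Taking $s=\lfloor(M/2)^{1/n}\rfloor$, we get $\Theta(M)\geq(M/2)^{1+1/n}-M/2$.

It follows that $\Phi/\prod_{k}\lambda_{k}^{\theta_{k}}$ is a polynomial.
On the torus $|\lambda_{1}|=\dots=|\lambda_{m}|=2^{\alpha/2}$
we have $|z_{j}|\leq C$, so $|\Phi|\leq N!\,C^{l_{d}}$.
The maximum principle and \eqref{e:fekete} give
$\sum_{k}\theta_{k}\leq Cl_{d}\leq CN^{1+1/n}$. Therefore
\begin{equation}\label{e:discrete}
\sum_{k=1}^{m}\sum_{I\in\mathcal{D}_{k}}\mu_{d}(I)^{1+1/n}\leq C+CmN^{-1/n}.
\end{equation}

A ball of radius $r\leq2^{-k}$ centered in $I\in\mathcal{D}_{k}$ is covered by $I$ and its neighbors.
By the subadditivity of $x^{1/n}$ and H\"older's inequality,
$$H_{r}(\mu_{d}):=\int\mu_{d}(\BB(t,r))^{1/n}d\mu_{d}(t)
\leq3^{q}\sum_{I\in\mathcal{D}_{k}}\mu_{d}(I)^{1+1/n}.$$
The functional $H_{r}$ is weakly lower semicontinuous,
since the indicator function of an open ball is an increasing limit of continuous functions.
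Let $\mu$ be a weak limit of a subsequence of the $\mu_{d}$.
By \eqref{e:discrete} and Fatou's lemma,
$\int_{2^{-m}}^{1}H_{r}(\mu)\frac{dr}{r}\leq C$ for every $m$.
Hence $\mathcal{E}_{n}(\mu)<\infty$.
\end{proof}

This proves $(3)\Rightarrow(1)$ and Corollary \ref{c:metric}.

\subsection{A balanced partition of the set of times}\label{s:tree}

Assume now that $E\subset[0,1]$ carries a probability measure $\mu$ of finite energy.
Then $\mu$ has no atoms.

We first separate the dyadic intervals by a random shift, as in \cite{NTV}.
For $\theta\in[0,1]$ let
$$E_{\theta}:=\{t\in E:\ \dist(t-\theta,2^{-k}\mathbb{Z})\geq4^{-k}/8\ \text{ for all }k\geq0\}.$$
For fixed $t\in E$, the $\theta$ with $t\notin E_{\theta}$ form a set of measure
at most $\sum_{k\geq0}2^{-k}/4=1/2$.
So $\mu(E_{\theta})\geq1/2$ for some $\theta$.
Replace $E$ by $E_{\theta}$, and $\mu$ by its normalized restriction.
From now on $\mathcal{D}_{k}$ denotes the dyadic intervals of length $2^{-k}$ shifted by $\theta$. Then
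\begin{equation}\label{e:sep}
|t-t'|\geq4^{-k-1}\quad\text{if }t,t'\in E\text{ lie in different intervals of }\mathcal{D}_{k}.
\end{equation}
Since $I\subset\BB(t,r)$ whenever $t\in I$ and $r>|I|$, the finiteness of the energy gives
\begin{equation}\label{e:dyadic}
\sum_{k\geq0}\sum_{I\in\mathcal{D}_{k}}\mu(I)^{1+1/n}<\infty.
\end{equation}

We construct a binary tree of subsets $S\subset E$, called nodes, with root $E$.
Given a node $S$, let $k(S)$ be the least $k\geq0$ such that
$\mu(S\cap I)\leq\frac{2}{3}\mu(S)$ for all $I\in\mathcal{D}_{k}$.
Group the pieces $S\cap I$, $I\in\mathcal{D}_{k(S)}$, into two children $S^{0},S^{1}$ with
$$\tfrac{1}{3}\mu(S)\leq\mu(S^{0}),\,\mu(S^{1})\leq\tfrac{2}{3}\mu(S).$$
To do so, take for $S^{0}$ a piece of measure at least $\frac13\mu(S)$ if there is one,
and otherwise add pieces until this measure is first reached. Finally put
$$\kappa(S):=\sum_{S'\supseteq S}(k(S')+1),$$
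the sum being taken over $S$ and its ancestors.

\begin{Lemma}\label{l:tree}
We have $\sum_{S}\kappa(S)\mu(S)^{1+1/n}<\infty$.
\end{Lemma}

\begin{proof}
The nodes $j$ generations below $S$ partition $S$,
and each has measure at most $(2/3)^{j}\mu(S)$. Hence
\begin{equation}\label{e:geom}
\sum_{S'\subseteq S}\mu(S')^{1+1/n}\leq C\mu(S)^{1+1/n}.
\end{equation}
Interchanging the sums, we see that it suffices to bound $\sum_{S}k(S)\mu(S)^{1+1/n}$.

For each $0\leq k<k(S)$ there is $I\in\mathcal{D}_{k}$ with $\mu(S\cap I)>\frac{2}{3}\mu(S)$.
Fix $I$, and consider all the nodes $S$ satisfying this inequality.
The maximal ones are disjoint, so their total measure is at most $\frac{3}{2}\mu(I)$.
By \eqref{e:geom}, the sum of $\mu(S)^{1+1/n}$ over all of these nodes is at most $C\mu(I)^{1+1/n}$.
Summing over $I$ and using \eqref{e:dyadic}, we obtain the lemma.
\end{proof}

\subsection{A lower bound for Vandermonde determinants}\label{s:lower}

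For $m\geq2$, let $\mathcal{P}$ be the span of the monomials $z^{\gamma}$
with $\gamma\in\{0,\dots,m-1\}^{n}$,
and let $W_{m}$ be the Vandermonde determinant of these monomials at $m^{n}$ points.
It is a homogeneous polynomial of degree $l\leq nm^{n+1}$.
It is unchanged by a common translation of the points,
because translations act unipotently on $\mathcal{P}$.

We cut the cube of exponents into boxes according to the tree.
A related cutting of diagrams of monomials is used by Dumnicki \cite{Du} for linear systems of plane curves.

\begin{Proposition}\label{p:lower}
For every $m\geq2$ there are $t_{1},\dots,t_{m^{n}}\in E$
and a $4$-Lipschitz map $h:[0,1]\to\CC^{n}$ with $h(0)=0$ such that
$$|W_{m}(h(t_{1}),\dots,h(t_{m^{n}}))|\geq e^{-Cm^{n+1}},$$
where $C$ is independent of $m$.
\end{Proposition}

\begin{proof}
\emph{Step 1: boxes.}
We attach to each node $S$ a half-open box $Q_{S}\subset\RR^{n}$ of volume $\mu(S)$.
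Let $Q_{E}=[0,1)^{n}$.
Given $Q_{S}$, let $\mathbf{e}_{S}$ be a coordinate vector parallel to a longest side,
and cut $Q_{S}$ orthogonally to $\mathbf{e}_{S}$ into $Q_{S^{0}}$ and $Q_{S^{1}}$.
By induction, the ratio of two sides of a box is at most $3$.
So all sides of $Q_{S}$ are at most $3\mu(S)^{1/n}$.

Let $\Gamma=(\frac{1}{m}\mathbb{Z})^{n}\cap[0,1)^{n}$ and $\Gamma_{S}=\Gamma\cap Q_{S}$.
Let $\mathcal{T}$ be the finite set of nodes $S$ for which
$\Gamma_{S^{0}}$ and $\Gamma_{S^{1}}$ are both nonempty.
For $S\in\mathcal{T}$, these two rectangular grids have the same cross-section, with $w$ points,
and they have $p_{0}$ and $p_{1}$ layers in the direction $\mathbf{e}_{S}$.
Put $b(S)=p_{0}p_{1}w$.
The longest side of $Q_{S}$ is at least $1/m$,
so $\Gamma_{S}$ has at most $6m\mu(S)^{1/n}$ layers in each direction. Thus
\begin{equation}\label{e:b}
b(S)\leq(6m)^{n+1}\mu(S)^{1+1/n}.
\end{equation}
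For complex variables $a=(a_{S})_{S\in\mathcal{T}}$ define
\begin{equation}\label{e:points}
z_{x}(a):=\sum_{S\in\mathcal{T}:\ x\in Q_{S^{1}}}a_{S}\,\mathbf{e}_{S}\in\CC^{n}\qquad(x\in\Gamma),
\end{equation}
and let $\Psi(a)=W_{m}((z_{x}(a))_{x\in\Gamma})$.
This is a polynomial with integer coefficients.

\emph{Step 2: the coefficient of $\prod_{S\in\mathcal{T}}a_{S}^{b(S)}$ in $\Psi$ is not zero.}
We work in the exterior algebra of the dual space $\mathcal{P}^{*}$.
Write $\partial^{\gamma}_{c}$ for the functional $f\mapsto\partial^{\gamma}f(c)/\gamma!$.
If $\Gamma_{S}$ is a nonempty grid of size $m_{1}\times\dots\times m_{n}$, put
$$\omega_{S}(c):=\bigwedge_{\gamma:\ 0\leq\gamma_{i}<m_{i}}\partial^{\gamma}_{c}.$$
We first show that, for $S\in\mathcal{T}$,
\begin{equation}\label{e:merge}
\omega_{S^{0}}(c)\wedge\omega_{S^{1}}(c+\xi\mathbf{e}_{S})
=\pm\,\xi^{b(S)}\big(\omega_{S}(c)+O(\xi)\big).
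\end{equation}
A polynomial $g$ in one variable has the Newton expansion
$$g(\zeta)\equiv\sum_{j<p_{0}}A_{j}(g)\zeta^{j}+\sum_{j<p_{1}}A_{p_{0}+j}(g)\,\zeta^{p_{0}}(\zeta-\xi)^{j}
\pmod{\zeta^{p_{0}}(\zeta-\xi)^{p_{1}}}.$$
The coefficients $A_{j}(g)$ are polynomial in $\xi$, and $A_{j}(g)=g^{(j)}(0)/j!$ when $\xi=0$.
The functionals $g^{(j)}(0)/j!$ $(j<p_{0})$ and $g^{(j)}(\xi)/j!$ $(j<p_{1})$
are obtained from the $A_{j}$ by a triangular matrix.
Its diagonal entries are $1$, taken $p_{0}$ times, and $\xi^{p_{0}}$, taken $p_{1}$ times.
So their exterior product is $\xi^{p_{0}p_{1}}\bigwedge_{j}A_{j}$.
Apply this to $g(\zeta)=\partial^{\gamma'}f(c+\zeta\mathbf{e}_{S})/\gamma'!$
for each of the $w$ multi-indices $\gamma'$ of the cross-section.
The product of these identities is \eqref{e:merge}.

Let $z_{x}^{S}$ be the part of the sum \eqref{e:points} which comes from $S$ and its descendants.
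We claim that, if $\Gamma_{S}\neq\emptyset$, then the coefficient of
$\prod_{S'\in\mathcal{T},\,S'\subseteq S}a_{S'}^{b(S')}$ in
$$\bigwedge_{x\in\Gamma_{S}}\partial^{0}_{c+z^{S}_{x}}$$
is $\pm\omega_{S}(c)$, with a sign independent of $c$.
This is clear if $\Gamma_{S}$ is one point, and we argue by induction towards the root.
If $S\notin\mathcal{T}$, the claim is the same as for the child whose box contains $\Gamma_{S}$.
If $S\in\mathcal{T}$, the two children involve disjoint sets of variables.
Extracting their coefficients leaves
$\pm\omega_{S^{0}}(c)\wedge\omega_{S^{1}}(c+a_{S}\mathbf{e}_{S})$,
and \eqref{e:merge} proves the claim.
Since $\omega_{E}(0)$ takes the value $\pm1$ on the monomial basis of $\mathcal{P}$,
the required coefficient of $\Psi$ is $\pm1$.

\emph{Step 3: the map $h$.}
By Cauchy's inequality, \eqref{e:b} and Lemma \ref{l:tree},
there is a point $a$ with $|a_{S}|=4^{-\kappa(S)}$ for all $S\in\mathcal{T}$ and
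$$|\Psi(a)|\geq4^{-\sum_{S\in\mathcal{T}}\kappa(S)b(S)}\geq e^{-Cm^{n+1}}.$$
Take a generation of the tree in which each box contains at most one point of $\Gamma$.
For $x\in\Gamma$, choose $t_{x}$ in the node of this generation whose box contains $x$.

Let $x\neq x'$, and let $S$ be the last node with $x,x'\in Q_{S}$.
Then $t_{x}$ and $t_{x'}$ lie in different children of $S$,
so $|t_{x}-t_{x'}|\geq4^{-k(S)-1}$ by \eqref{e:sep}.
Only $S$ and its descendants contribute to $z_{x}(a)-z_{x'}(a)$,
and $\kappa$ increases by at least one in each generation. Hence
$$|z_{x}(a)-z_{x'}(a)|\leq2\cdot\tfrac{4}{3}\cdot4^{-\kappa(S)}\leq4^{-k(S)}\leq4|t_{x}-t_{x'}|.$$
Extend $t_{x}\mapsto z_{x}(a)$ to a piecewise affine $4$-Lipschitz map on $[0,1]$,
and subtract its value at $0$.
By the translation invariance of $W_{m}$, the resulting map $h$ has the required properties.
\end{proof}

\subsection{From Lipschitz maps to Brownian paths}\label{s:gauss}

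We can now prove $(1)\Rightarrow(2)$.
Take $t_{j}$ and $h$ from Proposition \ref{p:lower}.
For a path $g$ write $W(g)=W_{m}(g(t_{1}),\dots,g(t_{m^{n}}))$.
Put $g=h/\|h'\|_{L^{2}}$.
Since $0<\|h'\|_{L^{2}}\leq4$, homogeneity gives $|W(g)|\geq e^{-Cm^{n+1}}$.

The paths $g$ and $ig$ are orthonormal in the real Cameron-Martin space. Hence
$$\zeta:=\int_{0}^{1}\sum_{j=1}^{n}\overline{g_{j}'(t)}\,dX^{j}_{t}$$
has independent standard Gaussian real and imaginary parts,
and $X-\zeta g$ is independent of $\zeta$.
As $W$ is homogeneous of degree $l$,
$$W(X)=W(g)\prod_{i=1}^{l}(\zeta-c_{i}),$$
where the roots $c_{i}$ depend only on $X-\zeta g$.
The law of $\zeta$ is invariant under rotations,
so $\Ex\log|\zeta-c|\geq\Ex\log|\zeta|>-\infty$ for every $c\in\CC$. Therefore
\begin{equation}\label{e:expect}
\Ex\log|W(X)|\geq-Cm^{n+1}.
\end{equation}

Let $R=\max(1,\max_{t\leq1}|X_{t}|)$, so that $\Ex\log R<\infty$, and let $d=m-1$.
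Expanding $W_{m}$ along the rows with $|\gamma|\leq d$, we get
$$|W(X)|\leq(m^{n})!\;R^{l}\;\delta_{d}(X(E))^{l_{d}}.$$
Together with \eqref{e:expect}, this gives $\Ex\log\delta_{d}(X(E))\geq-C$ for all $d\geq1$.
We also have the integrable upper bound $\log\delta_{d}(X(E))\leq\log R+C$.
By Fatou's lemma,
$$\Ex\log\delta(X(E))\geq-C.$$
So $\delta(X(E))>0$ almost surely, and $X(E)$ is almost surely non-pluripolar by Theorem \ref{t:LT}.
This completes the proof of Theorem \ref{t:capacity}. \qed

\subsection{Cantor sets}

\begin{Remark}\label{r:cantor}
Let $E$ be a symmetric Cantor set whose $j$-th stage consists of $2^{j}$ intervals of length $\ell_{j}$.
By the known capacity criterion for such sets \cite[Section 5.3]{AH},
Theorem \ref{t:capacity} says that $X(E)$ is almost surely pluripolar if and only if
$$\sum_{j}2^{-j/n}\log\frac{1}{\ell_{j}}=\infty.$$
Every set of finite $\Lambda_{n}$-measure has capacity zero \cite[Section 5.1]{AH},
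so Corollary \ref{c:metric} contains Theorem \ref{t:labutin} for compact sets.
Its hypothesis is strictly weaker: if $\log(1/\ell_{j})=2^{j/n}/j$ for large $j$,
then every bi-Lipschitz copy of $E$ in $\CC^{n}$ has capacity zero and infinite $\Lambda_{n}$-measure.
\end{Remark}

\begin{Remark}
The last example also shows that the exponent $2n+7$ in Theorem \ref{t:main}$(3)$
cannot be replaced by $n$. We have not determined the best exponent in that uniform statement.
\end{Remark}

\end{document}
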